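\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\hy}{\hat y}
\newcommand{\dd}{\mathfrak d}
\newcommand{\D}{\mathfrak D}
\newcommand{\E}{\mathfrak E}
\newcommand{\I}{\mathcal I}
\newcommand{\Scat}{\operatorname{Scat}^T}
\newcommand{\Hall}{\operatorname{HallScat}}
\newcommand{\wt}{\operatorname{wt}}

\title{A combinatorial model for every cluster scattering diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}

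\begin{document}

\begin{abstract}
Cluster scattering diagrams are defined by a consistency condition, and explicit combinatorial descriptions have been available only in special types.
We describe the cluster scattering diagram of an arbitrary skew-symmetrizable exchange matrix.
Its walls are indexed by binary trees, subject to conditions like those defining a Hall basis, and each wall function counts nested configurations of particles on circles.
This gives a cancellation-free counting rule for the Laurent coefficients of all cluster variables and theta functions, and places these coefficients in $\#\mathrm P$.
We also determine the support of the diagram by iterating rank-$2$ root systems, and we prove that every wall is normal to a root.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we construct the cluster scattering diagram of an exchange matrix $B$ as an explicit list of walls, and we exhibit each coefficient of each wall function as the size of an explicit finite set.
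The matrix $B$ may have any rank, and it need not be acyclic or skew-symmetric.
Cluster variables are sums over broken lines in this diagram \cite{GHKK}, so we also obtain a counting rule for the Laurent coefficients of every cluster variable.

Consistency determines the diagram order by order, but does not say where the walls are or what functions they carry.
Reading \cite{R} proposed to answer these questions with the combinatorics of root systems, and did so in acyclic finite type and in affine rank~$2$.
Reading and Stella \cite{RS} treated acyclic affine type, and Burcroff, Lee and Mou \cite{BLM1,BLM2} found a counting rule for all wall functions in rank~$2$.
For acyclic quivers, the wall functions record Euler characteristics of moduli spaces \cite{Br}.
In general rank there are formulas in terms of tropical curves and flow trees \cite{AB,CM,GPS}, but their terms are rational numbers of both signs.
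The situation for cluster variables is similar.
Their coefficients are known to be nonnegative \cite{GHKK,LS2}, and counting rules are known in special families, such as rank $2$ \cite{LS1} and surfaces \cite{MSW}.

In Section~\ref{two sec}, we describe the collision of two walls.
The new wall functions count configurations of particles on a circle that can be removed one at a time (Theorem~\ref{two thm}).
This is a version of the rank-$2$ formula of Burcroff, Lee and Mou.
We give a short independent proof, in a form that can be iterated: a configuration produced by one collision is a particle in the next.

Section~\ref{all sec} contains the main result, Theorem~\ref{main}.
In higher rank, arbitrarily many walls can meet along one cone of codimension~$2$, and the walls created there collide again at the same place.
The positivity proofs of \cite{BLM2,GHKK} deal with this by an induction that perturbs the diagram again at each step, and do not produce a list of walls.
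We use a collection process instead.
Whether two walls collide is then decided by comparing the two binary trees that record their histories, and we obtain one wall for each \emph{Hall tree} whose cone has codimension~$1$.
The rule for cluster variables and theta functions is Theorem~\ref{theta thm}.
The objects are defined recursively, as the elements of a Hall basis are, but each can be checked in polynomial time (Corollary~\ref{sharp P}).
Thus the rule is a combinatorial interpretation in the precise sense of \cite{Pak}.
To our knowledge, it is the first that applies to all exchange matrices.

In Section~\ref{root sec}, we return to root systems.
Theorem~\ref{support} describes the support of the diagram using only rank-$2$ root systems.
Theorem~\ref{root thm} says that every wall is normal to a root.
This was known for acyclic skew-symmetric $B$, and Reading stated the expectation that skew-symmetry is unnecessary \cite[Section~2.3]{R}.
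We show that acyclicity is unnecessary too.

We follow the conventions of \cite{R}, so our diagrams are transposed relative to \cite{GHKK} and have principal coefficients.

\section{Scattering diagrams in root notation}\label{back sec}

\subsection{Roots and co-roots}
Fix an $n\times n$ integer matrix $B=[b_{ij}]$ and positive integers $\delta_i^{-1}$ with $\delta_ib_{ij}=-\delta_jb_{ji}$.
Let $V$ be a real vector space with basis $\alpha_1,\dots,\alpha_n$, and put $\alpha_i^\vee=\delta_i^{-1}\alpha_i$.
These two bases span lattices $Q\supseteq Q^\vee$.
Write $Q^+$ for the set of nonzero vectors in $Q$ with nonnegative coordinates, and $|\phi|$ for the sum of the coordinates of $\phi\in Q^+$.
The basis of $V^*$ dual to the $\alpha_i^\vee$ is $\rho_1,\dots,\rho_n$, and it spans a lattice $P$.
The Cartan matrix $A$ has $a_{ii}=2$ and $a_{ij}=-|b_{ij}|$ for $i\ne j$.
Its Weyl group $W$ is generated by the reflections $s_i:\alpha_j\mapsto\alpha_j-a_{ij}\alpha_i$.

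The form $\omega$ given by $\omega(\alpha_i^\vee,\alpha_j)=b_{ij}$ is skew-symmetric, and it is integral on $Q^\vee\times Q$.
For $\phi\in V$, we write
\[\bar\phi=\omega(\,\cdot\,,\phi)\in V^*.\]

\subsection{Walls and consistency}
We use monomials $x^\lambda$ for $\lambda\in P$ and $\hy^\phi=y^\phi x^{\bar\phi}$ for $\phi\in Q$.
The \newword{degree} of $\hy^\phi$ is $|\phi|$.
Let $\nu\in Q^\vee\cap Q^+$, and let $h$ be a power series with constant term $1$ in the monomials $\hy^\phi$ with $\phi\in Q^+\cap\R\nu$.
Define an automorphism
\begin{equation}\label{Psi}
\Psi(\nu,h):\ x^\lambda\hy^\phi\longmapsto x^\lambda\hy^\phi\,h^{\br{\lambda,\nu}+\omega(\nu,\phi)}.
\end{equation}

A \newword{wall} is a pair $(\dd,f)$, where $\dd$ is a rational polyhedral cone spanning $\beta^\perp$ for some primitive $\beta\in Q^+$, and $f$ is a series in $\hy^\beta$ with constant term $1$.
Let $\beta^\vee$ be the primitive vector of $Q^\vee$ on the ray through $\beta$.
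Crossing the wall from the side where $\beta$ is positive applies $\Psi(\beta^\vee,f)$, and crossing the other way applies the inverse.
Later crossings are written on the left.
The wall is \newword{incoming} if $\bar\beta\in\dd$.

A \newword{scattering diagram} is a collection $\D$ of walls, only finitely many of which have nontrivial functions modulo any given degree.
It is \newword{consistent} if the product of the crossings along every generic loop is the identity.
A point $p$ is \newword{general} if it lies in at most one rational hyperplane, and then $f_p(\D)$ is the product of the functions on the walls containing $p$.
Two diagrams are equivalent exactly when they have the same $f_p$ at all general points \cite[Lemma~1.9]{GHKK}.
Up to equivalence, there is a unique consistent diagram $\Scat(B)$ whose incoming walls are the $n$ \newword{initial walls} $(\alpha_i^\perp,1+\hy^{\alpha_i})$.
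See \cite[Theorem~1.12]{GHKK} and \cite[Section~2.3]{R}.

\subsection{Ordered products}
The derivations
\[D_\phi:x^\lambda\hy^\psi\mapsto(\br{\lambda,\phi}+\omega(\phi,\psi))\,x^\lambda\hy^{\phi+\psi}\qquad(\phi\in Q^+)\]
satisfy $[D_\phi,D_\psi]=\omega(\phi,\psi)D_{\phi+\psi}$.
The automorphisms $\Psi(\nu,h)$ are the exponentials of the series in those $D_\phi$ with $\phi$ parallel to $\nu$.
Thus identities among them are identities in a pronilpotent group, and remain true when $\lambda$ in \eqref{Psi} is any vector of $V^*$.

Let $L\subseteq V$ be a plane on which $\omega$ is not zero.
Order the rays through $L\cap Q^+$ by putting $\phi$ before $\psi$ when $\omega(\phi,\psi)>0$.
A product of factors $\Psi(\nu,h)$ with $\nu\in L$ is \newword{increasing} or \newword{decreasing} if its rays are so from left to right.
We need two standard facts; see \cite[Section~1]{GPS} and \cite{KS}.
\begin{enumerate}[(F1)]
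\item Every product of such factors equals a unique decreasing product with one factor for each ray.
\item Modulo degrees greater than $K$, changing a coefficient of degree $K$ in $h$ multiplies $\Psi(\nu,h)$ by a central element, the exponential of a multiple of the corresponding $D_\phi$.
\end{enumerate}

\section{The collision of two walls}\label{two sec}

\subsection{Particles on a circle}
A \newword{wall datum} $\sigma$ consists of a vector $\nu_\sigma\in Q^\vee\cap Q^+$ and a set of \newword{$\sigma$-particles}.
Each particle $e$ has a \newword{weight} $\wt(e)\in Q^+\cap\R\nu_\sigma$, and there are finitely many particles of each weight.
Put
\[h_\sigma=1+\sum_e\hy^{\wt(e)},\qquad\Psi_\sigma=\Psi(\nu_\sigma,h_\sigma).\]

Let $\sigma$ and $\tau$ be wall data with $w=\omega(\nu_\sigma,\nu_\tau)>0$.
The \newword{load} of a $\sigma$-particle $e$ is $\omega(\wt(e),\nu_\tau)$, and the load of a $\tau$-particle $e$ is $\omega(\nu_\sigma,\wt(e))$.
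Loads are positive integers.

Given positive integers $m$ and $l$, mark the circle $\R/ml\Z$ with $m$ \newword{$\sigma$-slots} at the points $\frac12+l\Z$ and $l$ \newword{$\tau$-slots} at the points $m\Z$.
A \newword{configuration} places one $\sigma$-particle or nothing on each $\sigma$-slot, and one $\tau$-particle or nothing on each $\tau$-slot.
The same particle may be used many times.
We extend configurations periodically to $\R$.
\begin{itemize}
\item A $\sigma$-slot $u$ is \newword{blocked} if, in some interval $[u,s]$, the total load of the $\tau$-particles is at least the number of $\sigma$-slots.
\item A $\tau$-slot $v$ is \newword{blocked} if, in some interval $[s,v]$, the total load of the $\sigma$-particles is at least the number of $\tau$-slots.
\end{itemize}
All other slots are \newword{free}.
A configuration is \newword{peelable} if it can be emptied by removing particles one at a time, each from a slot that is free at that moment.
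Removing a particle never blocks a free slot, so every subconfiguration of a peelable configuration is peelable.

Now let $a$ and $b$ be coprime positive integers.
For each $\kappa\ge1$, let $(m,l)$ be the solution of
\begin{equation}\label{ml}
bl-am=1,\qquad m>\kappa b
\end{equation}
with $m$ smallest.
A configuration on this circle is \newword{tight} if
\begin{enumerate}[(i)]
\item its $\sigma$-particles have total load $\kappa a$, and its $\tau$-particles have total load $\kappa b$;
\item every $\sigma$-particle is on a blocked slot; and
\item it is peelable.
\end{enumerate}
The wall datum $[\sigma,\tau]_{a,b}$ has vector $a\nu_\sigma+b\nu_\tau$, and its particles are the tight configurations, for all $\kappa\ge1$.
The weight of a configuration is the sum of the weights of its particles.
By (i), this is $\kappa(a\nu_\sigma+b\nu_\tau)/w$.

\begin{theorem}\label{two thm}
If $\omega(\nu_\sigma,\nu_\tau)>0$, then
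\[\Psi_\sigma\Psi_\tau=\Psi_\tau\Bigl(\prod_{a,b}\Psi_{[\sigma,\tau]_{a,b}}\Bigr)\Psi_\sigma,\]
where the product is over coprime positive integers, with $b/a$ decreasing from left to right.
\end{theorem}

\begin{example}\label{affine ex}
Let $\sigma$ and $\tau$ have vectors $\alpha_1^\vee$ and $\alpha_2^\vee$ and one particle each, of weights $\alpha_1$ and $\alpha_2$.
If $B=\begin{bsmallmatrix}0&2\\-2&0\end{bsmallmatrix}$, then both loads are $2$.
For $(a,b)=(1,1)$ and $\kappa=2$ we have $(m,l)=(3,4)$.
There are two tight configurations, with occupied slots $(\frac92;0)$ and $(\frac{17}2;3)$.

If $B=\begin{bsmallmatrix}0&1\\-4&0\end{bsmallmatrix}$, then the loads are $4$ and $1$.
For $(a,b)=(2,1)$ and $\kappa=2$ we have $(m,l)=(3,7)$.
There are three tight configurations: $(\frac{15}2;15,0)$, $(\frac{15}2;18,0)$ and $(\frac{29}2;3,6)$.
These counts are the linear coefficients of the functions $(1-t)^{-2}$ and $(1+t)(1-t)^{-2}$ of \cite[Theorem~3.4]{R}.
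\end{example}

We prepare for the proof with two lemmas.
Write $I$ and $J$ for the total loads of the $\sigma$-particles and the $\tau$-particles of a configuration.
The proofs use only that the slots of each kind are equally spaced.
Reflecting the circle therefore shows that both lemmas also hold with $(\sigma,I,m)$ and $(\tau,J,l)$ exchanged.

\begin{lemma}\label{count}
If $J<m$, then exactly $m-J$ of the $\sigma$-slots are free.
If $u$ is blocked, then the interval $[u,s]$ that shows this can be chosen to end at a $\tau$-particle and to have length less than $ml$.
\end{lemma}
\begin{proof}
Let $H:\R\to\Z$ be a right-continuous step function that rises by $1$ at each $\sigma$-slot and falls at each $\tau$-particle by its load.
Then $H(s+ml)=H(s)+m-J$.
A $\sigma$-slot at which $H$ rises from $k-1$ to $k$ is free exactly when $H\ge k$ from then on.
For each integer $k$ there is exactly one such slot in $\R$, so there are $m-J$ in each period.
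For the second assertion, take the first $s>u$ with $H(s)<H(u)$, and use $H(s-ml)<H(s)$.
\end{proof}

\begin{lemma}\label{slope}
Suppose that a nonempty peelable configuration has $J<m$ and has all its $\sigma$-particles on blocked slots.
Then $Im<Jl$.
\end{lemma}
\begin{proof}
Between two consecutive free $\sigma$-slots, $H$ starts and ends at some level $k$ and never goes below it.
Its excursions above that level are intervals $[u_0,v_0]$, where $u_0$ is a $\sigma$-slot, $v_0$ is an occupied $\tau$-slot, and $H>k=H(v_0)$ on $[u_0,v_0)$.
Every particle lies in an excursion, so it is enough to prove the inequality for the loads $I'$ and $J'$ in one excursion.
The excursion contains exactly $J'$ of the $\sigma$-slots, so $v_0-u_0<J'l$.

Fix an order of peeling, and let $s\in[u_0,v_0]$.
Until some particle in $[s,v_0]$ is removed, each $\sigma$-slot $u\in[s,v_0]$ is blocked, as the interval $[u,v_0]$ shows.
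So the first particle removed from $[s,v_0]$ sits on a $\tau$-slot $v$.
This slot is free at a moment when all the $\sigma$-particles in $[s,v]$ are present.
Their total load is therefore at most the number of $\tau$-slots in $[s,v)$.

Apply this with $s=u_0$, then with $s$ just after $v$, and so on until $v=v_0$.
Adding the resulting inequalities shows that $I'$ is at most the number of $\tau$-slots in $[u_0,v_0)$.
Hence $I'm\le v_0-u_0<J'l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two thm}]
Write $X=\hy^{\nu_\sigma/w}$ and $Y=\hy^{\nu_\tau/w}$, so that a particle of load $k$ contributes $X^k$ to $h_\sigma$ or $Y^k$ to $h_\tau$.
By (F1), a factorization of the stated shape exists, with factors $\Psi(a\nu_\sigma+b\nu_\tau,h_{a,b})$ for some series $h_{a,b}$ in $X^aY^b$.
The two extreme factors are identified by setting $X=0$ or $Y=0$.
We must compute the coefficient of $X^{\kappa a}Y^{\kappa b}$ in $h_{a,b}$.

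Take any solution $(m,l)$ of \eqref{ml}, and work modulo $X^{\kappa a+1}$ and $Y^{\kappa b+1}$.
All surviving monomials $X^IY^J$ have $I<l$ and $J<m$.
Let $z=x^\lambda$, where $\br{\lambda,\nu_\sigma}=-m$ and $\br{\lambda,\nu_\tau}=l$.
Then
\begin{equation}\label{actions}
\Psi_\sigma^{-1}(zX^IY^J)=zX^IY^Jh_\sigma^{m-J},\qquad
\Psi_\tau(zX^IY^J)=zX^IY^Jh_\tau^{l-I}.
\end{equation}

Let $G$ be the sum of $X^IY^J$ over all peelable configurations.
Let $G_\sigma$ be the sum over those with no particle on a free $\sigma$-slot, and define $G_\tau$ similarly.
The set of free $\sigma$-slots depends only on the $\tau$-particles.
Changing the contents of these slots does not affect peelability, since they can be emptied first.
Lemma~\ref{count} and \eqref{actions} therefore give $zG=\Psi_\sigma^{-1}(zG_\sigma)$.
In the same way, $zG=\Psi_\tau(zG_\tau)$.

Write $\Psi_\sigma\Psi_\tau=\Theta_+\Psi(a\nu_\sigma+b\nu_\tau,h_{a,b})\Theta_-$, where $\Theta_+$ involves only monomials with $Ja>Ib$, and $\Theta_-$ only monomials with $Ja<Ib$.
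We have shown that
\begin{equation}\label{two sides}
\Theta_+^{-1}(zG_\sigma)=\Psi(a\nu_\sigma+b\nu_\tau,h_{a,b})\,\Theta_-(zG_\tau).
\end{equation}
By \eqref{ml}, $b(Jl-Im)=J+m(Ja-Ib)$, and $0\le J<m$.
So Lemma~\ref{slope} shows that every monomial of $G_\sigma$ has $Ja\ge Ib$, and every nonconstant monomial of $G_\tau$ has $Ja<Ib$.

Now extract the terms of \eqref{two sides} with $Ja=Ib$.
On the left we get the corresponding terms of $zG_\sigma$.
On the right we get $zh_{a,b}^{bl-am}=zh_{a,b}$.
The coefficient of $X^{\kappa a}Y^{\kappa b}$ in $G_\sigma$ is the number of tight configurations, so the proof is complete.
\end{proof}

\begin{remark}\label{credit BLM}
Blocked slots are the shadows of Lee, Li and Zelevinsky \cite{LLZ}, and peelable configurations play the role of their compatible pairs and of Rupel's compatible gradings \cite{Ru}.
The idea of isolating a wall function by means of a Dyck path that satisfies a determinant condition like \eqref{ml} is due to Burcroff, Lee and Mou \cite{BLM1,BLM2}, as is the word ``tight.''
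The proof above avoids the theory of greedy elements.
\end{remark}

\subsection{Real and imaginary walls}
Call a wall datum $\sigma$ \newword{real} if it has exactly one particle, and in that case define $\eta_\sigma>0$ by writing the weight of the particle as $\nu_\sigma/\eta_\sigma$.
Call $\sigma$ \newword{imaginary} if it has infinitely many particles, and in that case put $\eta_\sigma=0$.
If $\sigma$ and $\tau$ are each real or imaginary, define a quadratic form on the span of their vectors by
\begin{equation}\label{form}
N(a\nu_\sigma+b\nu_\tau)=\eta_\sigma a^2+\eta_\tau b^2-\omega(\nu_\sigma,\nu_\tau)\,ab.
\end{equation}

\begin{proposition}\label{trichotomy}
Suppose $\sigma$ and $\tau$ are each real or imaginary, and let $\chi=[\sigma,\tau]_{a,b}$.
\begin{enumerate}[\rm(i)]
\item If $N(\nu_\chi)\le0$, then $\chi$ is imaginary.
\item Suppose $\sigma$ and $\tau$ are real, and $\nu_\chi$ is in the orbit of $\nu_\sigma$ or $\nu_\tau$ under the group generated by the $N$-orthogonal reflections in these two vectors.
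Then $\chi$ is real and $\eta_\chi=N(\nu_\chi)$.
\item In all other cases, $\chi$ has no particles.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that $\sigma$ and $\tau$ are real, with loads $c=w/\eta_\sigma$ and $d=w/\eta_\tau$.
The tight configurations are then the same as for the initial walls of $\begin{bsmallmatrix}0&d\\-c&0\end{bsmallmatrix}$, and $N(\nu_\chi)/w=a^2/c+b^2/d-ab$.
In that diagram, a ray with $N>0$ carries the function $1+\hy^\beta$ if it is normal to a real root $\beta$, and is trivial otherwise \cite[Section~3.1, Example~4.2]{R}.
This gives (ii) and (iii).
If $N(\nu_\chi)=0$, then $cd=4$, and the function is not a polynomial by \cite[Theorem~3.4]{R}.

Let $N(\nu_\chi)<0$.
This says that $\xi+\zeta<1$, where $\xi=a/(bc)$ and $\zeta=b/(ad)$.
Let $\kappa$ be any multiple of $cd$, and put $i=\kappa a/c$ and $j=\kappa b/d$.
The proof of Theorem~\ref{two thm} applies to every solution of \eqref{ml}, so it is enough to find a tight configuration when $m$ is very large.

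Since $\gcd(m,l)=1$, there is a $\sigma$-slot $u_0$ such that $u_0+\frac12$ is a $\tau$-slot.
Put $R=\kappa am+\frac12$ and $v_0=u_0+R$.
Occupy the first $i$ of the $\sigma$-slots and the last $j$ of the $\tau$-slots in $[u_0,v_0]$.
As $m\to\infty$, we have $il/R\to\xi$ and $jm/R\to\zeta$, so all the $\sigma$-particles precede all the $\tau$-particles.
Since $R<\kappa bl$, the interval has at most $\kappa b$ of the $\sigma$-slots.
Thus every $\sigma$-particle is blocked.

Peel from the two ends for as long as possible.
If one kind of particle is exhausted, then the remaining particles are free.
Otherwise, for some $r<i$ and $r'<j$, the outermost remaining particles $u=u_0+rl$ and $v=v_0-r'm$ are both blocked.
Since $m/l<d$, at most $d$ of the $\sigma$-slots lie between consecutive $\tau$-slots.
By Lemma~\ref{count}, the whole interval $[u,v]$ therefore shows that $u$ is blocked.
Since $l/m<c$, it also shows that $v$ is blocked.
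Hence
\[d(j-r')l>v-u\qquad\text{and}\qquad c(i-r)m>v-u.\]
The second inequality fails if $r=r'=0$.
For any other $(r,r')$, dividing by $R$ and letting $m\to\infty$ gives $\max(r/i,r'/j)\le\xi r/i+\zeta r'/j$, which is false.
So for large $m$ the configuration is peelable, and (i) holds.

Now suppose $\sigma$ or $\tau$ is imaginary.
An imaginary datum has particles of arbitrarily large load, and restricting to one particle of each kind selects a subset of the tight configurations.
So (i) follows from the real case when $N(\nu_\chi)<0$.
This covers the case where both are imaginary.

It remains to treat an imaginary $\sigma$ and a real $\tau$ of load $d$, with $b\ge da$; the opposite case is symmetric.
If $b=da$, then $\nu_\chi=\nu_\sigma+d\nu_\tau$, and (ii) gives one tight configuration for each $\sigma$-particle.
To exclude $b>da$, put $g=h_\sigma(X(1+Y^d))$.
For $z$ as in \eqref{actions}, with $m$ and $l$ now arbitrary,
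\[\Psi_\tau^{-1}\Psi_\sigma\Psi_\tau(z)=z\,g^{-m}\Bigl(1+Y^d\,\frac{g^d-1}{1+Y^d}\Bigr)^{l}.\]
Only monomials $X^IY^J$ with $J\le dI$ occur here.
If a monomial with $J>dI$ occurred in some $h_{a,b}$, then one of least degree would occur here for suitable $m$ and $l$.
\end{proof}

\begin{remark}
The nonvanishing in Proposition~\ref{trichotomy}(i) for two real walls is the known density of the rank-$2$ diagram.
See \cite{BLM2,DM,GL}, and see \cite{GP} for the earlier result of Gross and Pandharipande.
\end{remark}

\section{Scattering diagrams of arbitrary type}\label{all sec}

\subsection{Hall trees}
A \newword{tree} is either a \newword{leaf} $i\in\{1,\dots,n\}$ or an expression $[\sigma,\tau]_{a,b}$, where $\sigma$ and $\tau$ are trees with $\omega(\nu_\sigma,\nu_\tau)>0$, and $a$ and $b$ are coprime positive integers.
Each tree is a wall datum.
The leaf $i$ has vector $\alpha_i^\vee$ and one particle, of weight $\alpha_i$, and the brackets are interpreted as in Section~\ref{two sec}.
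The \newword{plane} of $[\sigma,\tau]_{a,b}$ is the span of $\nu_\sigma$ and $\nu_\tau$.

Each tree also has a rational polyhedral cone, contained in the hyperplane orthogonal to its vector.
The cone of a leaf is $\dd(i)=\alpha_i^\perp$, and the cone of $\chi=[\sigma,\tau]_{a,b}$ is
\begin{equation}\label{cone}
\dd(\chi)=\bigl(\dd(\sigma)\cap\dd(\tau)\bigr)-\R_{\ge0}\,\bar\nu_\chi.
\end{equation}

Fix any total order on trees, for instance the lexicographic order on the expressions.
Write $\sigma\prec\tau$ if $\omega(\nu_\sigma,\nu_\tau)>0$, or if $\nu_\sigma$ and $\nu_\tau$ are parallel and $\sigma$ is earlier in the fixed order.
Let $L$ be a plane on which $\omega$ is not zero.
Then $\prec$ totally orders the trees whose vectors lie in $L$.
Such a tree is \newword{new} in $L$ if its plane is $L$, and \newword{old} in $L$ otherwise.
Leaves are old.

We define a second total order on these trees.
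The \newword{address} of an old tree $\chi$ is the one-term sequence $(\chi)$.
The address of a new tree $\chi=[\sigma,\tau]_{a,b}$ is the address of $\tau$ followed by the two terms $\sigma,\chi$.
Write $\chi\lhd_L\chi'$ if one of the following holds:
\begin{itemize}
\item the first term of the address of $\chi$ is $\prec$ that of $\chi'$;
\item the address of $\chi$ is a proper initial segment of the address of $\chi'$;
\item the first terms agree, and at the first place where the addresses differ, the term for $\chi$ is $\succ$ the term for $\chi'$.
\end{itemize}

Every leaf is a \newword{Hall tree}.
A tree $[\sigma,\tau]_{a,b}$ with plane $L$ is a Hall tree if $\sigma$ and $\tau$ are Hall trees and
\begin{enumerate}[(H1)]
\item if $\tau=[\sigma',\tau']_{a',b'}$ is new in $L$, then $\sigma'\prec\sigma$; and
\item $\sigma\lhd_L\tau$.
\end{enumerate}
Both conditions are automatic when $\sigma$ and $\tau$ are old in $L$.

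Let $k_\chi$ be the largest integer such that $\nu_\chi/k_\chi\in Q^\vee$.
Define
\[\Hall(B)=\bigl\{(\dd(\chi),h_\chi^{k_\chi}):\chi\text{ is a Hall tree and }\dim\dd(\chi)=n-1\bigr\}.\]
Crossing the wall of $\chi$ applies $\Psi_\chi^{\pm1}$.
A particle of $[\sigma,\tau]_{a,b}$ contains particles of both $\sigma$ and $\tau$, and its weight determines $(a,b)$ once $\sigma$ and $\tau$ are given.
By induction, only finitely many trees have a particle of degree at most $K$.
So $\Hall(B)$ is a scattering diagram.

The main result of the paper is the following.

\begin{theorem}\label{main}
For every exchange matrix $B$, the diagram $\Scat(B)$ is equivalent to $\Hall(B)$.
That is, at every general point $p$,
\[f_p(\Scat(B))=\prod_{\chi}\Bigl(1+\sum_e\hy^{\wt(e)}\Bigr)^{k_\chi},\]
where $\chi$ runs over the Hall trees with $p\in\dd(\chi)$, and $e$ runs over the $\chi$-particles.
\end{theorem}

\begin{example}\label{cycle ex}
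Let $B$ be skew-symmetric of rank $3$, with $b_{12}=r$, $b_{23}=s$ and $b_{31}=t$, where $r>s>t>0$.
Put $\phi=\alpha_1+\alpha_2+\alpha_3$.
Three Hall trees have particles of weight $\phi$.
We list them with the subscripts $1,1$ omitted.
\[\begin{array}{c|c|c}
\text{tree}&\text{generators of the cone}&\text{particles of weight }\phi\\\hline
[[1,2],3]&\rho_2-\rho_1,\ -\bar\phi&r(s-t)\\{}
[1,[2,3]]&\rho_3-\rho_2,\ -\bar\phi&s(r-t)\\{}
[[3,1],2]&\rho_1-\rho_3,\ -\bar\phi&t(r-s)
\end{array}\]
The first cone is contained in the third, and the second lies on the other side of $-\bar\phi$.
Since $r(s-t)+t(r-s)=s(r-t)$, the coefficient of $\hy^\phi$ does not jump at $-\bar\phi$.
It equals $s(r-t)$ between $\rho_3-\rho_2$ and $\rho_2-\rho_1$, equals $t(r-s)$ between $\rho_2-\rho_1$ and $\rho_1-\rho_3$, and is zero on the rest of $\phi^\perp$.
\end{example}

\subsection{Collection}
We first treat a single plane $L$ on which $\omega$ is not zero.
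Let $\I$ be a family of wall data with vectors in $L$, having in total finitely many particles of each weight.
Regard the members of $\I$ as old in $L$.
Let $\I^*$ be the smallest family that contains $\I$ and is closed under the brackets that satisfy (H1) and (H2).

\begin{proposition}\label{collect}
The product of the $\Psi_\chi$ for $\chi\in\I$, in increasing $\prec$ order, equals the product of the $\Psi_\chi$ for $\chi\in\I^*$, in decreasing $\prec$ order.
\end{proposition}
\begin{proof}
Work modulo degrees greater than $K$, and discard the data that have no particle of degree at most $K$.
Any bracket involving a discarded datum is also discarded.
List the remaining members of $\I^*$ as $\sigma_1\prec\cdots\prec\sigma_M$.
Let $S_k$ be the set of those $\sigma_j$ with $j>k$ that either belong to $\I$ or have the form $[\sigma_i,\tau]_{a,b}$ with $i\le k$.
We claim that the increasing product over $\I$ equals
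\begin{equation}\label{stage}
\Bigl(\prod_{\chi\in S_k}\Psi_\chi\Bigr)\Psi_{\sigma_k}\cdots\Psi_{\sigma_1},
\end{equation}
where the product over $S_k$ is in increasing $\lhd_L$ order.
This holds for $k=0$, because $\lhd_L$ and $\prec$ agree on $\I$.
The case $k=M$ is the proposition.

Assume the claim for $k$, and put $\sigma=\sigma_{k+1}$.
The first entry of a bracket is $\prec$ the bracket, so $\sigma\in S_k$.
Move $\Psi_\sigma$ to the right end of the product over $S_k$.
It passes each $\Psi_\tau$ with $\tau\in S_k$ and $\sigma\lhd_L\tau$, and all these $\tau$ satisfy $\sigma\prec\tau$.
If $\nu_\tau$ is parallel to $\nu_\sigma$, the two factors commute.
Otherwise, Theorem~\ref{two thm} inserts the factors $\Psi_{[\sigma,\tau]_{a,b}}$ immediately after $\Psi_\tau$, in decreasing order.
For $\tau\succ\sigma$, membership in $S_k$ is exactly condition (H1), and $\sigma\lhd_L\tau$ is (H2).
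So the factors now present are indexed by $S_{k+1}$.

It remains to check their order.
By (H1), the second, fourth, sixth, \dots\ terms of an address increase under $\prec$.
For a member of $S_k$, they are therefore all $\prec\sigma$.
The address of $[\sigma,\tau]_{a,b}$ extends the address of $\tau$ with next term $\sigma$.
So in the order $\lhd_L$ on $S_{k+1}$, these brackets come directly after $\tau$ and before every other extension of its address.
Among themselves they appear in decreasing $\prec$ order.
This is where they were inserted.
\end{proof}

\subsection{Following the flow}
We now prove Theorem~\ref{main} by comparing the two diagrams along lines in the directions $\bar\phi$.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $K$ and work modulo degrees greater than $K$.
Discard the walls of $\Scat(B)$ with trivial functions and the trees with no particle of degree at most $K$.
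Choose a finite arrangement of rational hyperplanes that contains $\phi^\perp$ for all $\phi\in Q^+$ with $|\phi|\le K$, and such that every remaining wall and every remaining cone $\dd(\chi)$ is a union of faces.
For each diagram, $f_p$ is constant on the relative interior of each face of codimension~$1$.

Let $q$ be a relative interior point of a face of codimension $2$.
Write the span of this face as $L^\perp$, and suppose $\omega$ is not zero on $L$.
For primitive $\psi\in L\cap Q^+$, we have $\bar\psi\notin L^\perp$.
Let $f_\psi^+$ and $f_\psi^-$ be the functions that a given diagram attaches to the faces containing $q+\varepsilon\bar\psi$ and $q-\varepsilon\bar\psi$, for small $\varepsilon>0$.
We claim that both diagrams satisfy
\begin{equation}\label{local}
\prod_{\text{increasing}}\Psi(\psi^\vee,f_\psi^+)=\prod_{\text{decreasing}}\Psi(\psi^\vee,f_\psi^-).
\end{equation}

There are two ways around $q$ from the region where all the $\psi$ are positive to the region where all are negative.
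One crosses the faces containing the points $q+\varepsilon\bar\psi$.
Since $\br{q+\varepsilon\bar\psi,\psi'}=\varepsilon\omega(\psi',\psi)$, it crosses the later rays first, and its product is the left side of \eqref{local}.
The other gives the right side.
So \eqref{local} holds for every consistent diagram.

For $\Hall(B)$, consider a Hall tree $\chi$ with $q\in\dd(\chi)$.
Then $\nu_\chi\in L$.
If $\chi$ is old in $L$, then $\dd(\chi)$ contains both points $q\pm\varepsilon\bar\nu_\chi$.
This is clear for a leaf.
For $\chi=[\sigma,\tau]_{a,b}$, write $q=q'-s\bar\nu_\chi$ as in \eqref{cone}.
If $s$ were $0$, then $\nu_\sigma$ and $\nu_\tau$ would lie in $L$, and $\chi$ would be new.
So $s>0$, as required.
If instead $\chi=[\sigma,\tau]_{a,b}$ is new in $L$, then $\dd(\chi)\cap L^\perp=\dd(\sigma)\cap\dd(\tau)$, and $\dd(\chi)$ contains $q-\varepsilon\bar\nu_\chi$ but not $q+\varepsilon\bar\nu_\chi$.

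In both cases $\dd(\chi)$ meets the relative interior of a face of codimension $1$, so it has dimension $n-1$.
Let $\I$ be the set of Hall trees that are old in $L$ and whose cones contain $q$.
We have shown that the left side of \eqref{local} is the product over $\I$, and the right side is the product over $\I^*$.
So \eqref{local} follows from Proposition~\ref{collect}.

The incoming walls of $\Hall(B)$ are the initial walls.
Indeed, for $\chi=[\sigma,\tau]_{a,b}$, the vector $\nu_\sigma$ is nonpositive on $\dd(\chi)$, while $\br{\bar\nu_\chi,\nu_\sigma}=b\,\omega(\nu_\sigma,\nu_\tau)>0$.

Assume by induction that the functions of the two diagrams agree in degrees less than $K$.
Let $\phi\in Q^+$ with $|\phi|=K$.
On each face of codimension $1$ in $\phi^\perp$, let $\Delta$ be the difference between the two coefficients of $\hy^\phi$.
Choose a generic point $p$ in such a face, and follow the half-line $p+s\bar\phi$, for $s\ge0$.
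It avoids the faces of codimension greater than $2$, and meets finitely many faces of codimension $2$.
At each such meeting, $\bar\phi\notin L^\perp$ because $p\notin L^\perp$.
So $\omega$ is not zero on $L$, and \eqref{local} applies.
By (F2), the left sides of \eqref{local} for the two diagrams differ by a central factor, and so do the right sides.
Comparing the coefficients of $D_\phi$ in these factors shows that $\Delta$ is the same on both sides of the meeting.

Thus $\Delta$ is constant along the half-line.
For large $s$, the half-line stays in a single face, and this face contains $\bar\phi$.
Every wall containing this face is incoming, hence initial, so $\Delta=0$ there.
The same conclusion holds when $\bar\phi=0$ and the half-line is a point.
\end{proof}

\begin{remark}
Proposition~\ref{collect} is modeled on P.~Hall's collection process and on Lazard elimination; see \cite{Re}.
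Reordering by repeated exchanges of adjacent factors also underlies Nakanishi's algorithm \cite{Na}, which uses the pentagon relation with fractional exponents.
Following the direction $\bar\phi$ is the attractor flow of \cite{AB,KS}, and \eqref{cone} is the way walls are created in \cite[Appendix~C]{GHKK}.

The proof does not use the positivity theorem of \cite{GHKK}.
It also applies unchanged when the leaf $i$ has any set of particles, with weights in $\Z_{>0}\alpha_i$.
This covers the generalized cluster scattering diagrams of \cite{BLM2}, when the initial functions have nonnegative integer coefficients.
\end{remark}

\subsection{Cluster variables and theta functions}
Fix a point $p$ with positive coordinates that lies in no rational hyperplane.
For $0\ne\lambda\in P$, the theta function $\vartheta_\lambda$ is the sum over broken lines for $\lambda$ ending at $p$, as in \cite[Section~2.3]{R}.
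It does not depend on $p$.
When $\lambda$ is the $\mathbf g$-vector of a cluster monomial, $\vartheta_\lambda$ is that cluster monomial, and $x^{-\lambda}\vartheta_\lambda$ is its $F$-polynomial.
See \cite[Theorem~4.9]{GHKK} and \cite[Theorem~2.5]{R}.

A \newword{bend} for $\mu\in P$ is a finite nonempty set $M$ of triples $(\chi,j,e)$, where $\chi$ is a Hall tree, $j$ is an integer with $1\le j\le|\br{\mu,\nu_\chi}|$, and $e$ is a $\chi$-particle.
We require that all the vectors $\nu_\chi$ be parallel and that no two triples have the same $(\chi,j)$.
The weight of $M$ is the sum of the weights of its particles.

A \newword{Hall line} for $\lambda$ is a sequence $(M_1,\dots,M_r)$, with $r\ge0$, that satisfies the following conditions.
Put $\lambda_0=\lambda$ and $\lambda_k=\lambda_{k-1}+\overline{\wt(M_k)}$.
\begin{enumerate}[(i)]
\item $M_k$ is a bend for $\lambda_{k-1}$.
\item There are points $p_1,\dots,p_r$ and $p_{r+1}=p$ such that $p_k\in p_{k+1}+\R_{>0}\lambda_k$, and $p_k\in\dd(\chi)$ for every tree $\chi$ in $M_k$.
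\end{enumerate}
The points $p_k$ are unique, since $\br{\lambda_k,\nu_\chi}=\br{\lambda_{k-1},\nu_\chi}\ne0$.

\begin{theorem}\label{theta thm}
For every exchange matrix $B$, the coefficient of $x^\lambda\hy^\phi$ in $\vartheta_\lambda$ is the number of Hall lines for $\lambda$ of total weight $\phi$.
In particular, this rule gives the $F$-polynomial of every cluster variable and cluster monomial.
\end{theorem}
\begin{proof}
By Theorem~\ref{main}, we may compute with $\Hall(B)$.
A broken line with current exponent $\mu$ travels with velocity $-\mu$.
When it bends at a point $p'$, its monomial is multiplied by a nonconstant term of
\[\prod_{\chi\,:\,p'\in\dd(\chi)}h_\chi^{|\br{\mu,\nu_\chi}|}.\]
The coefficient of that term counts the bends for $\mu$, of the given weight, whose cones contain $p'$.
So Hall lines are broken lines together with a choice of such a bend at each turning point.

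We must also check that a Hall line avoids all rational subspaces of codimension~$2$, as broken lines are required to do.
No nonzero rational linear form vanishes on the line $p+\R\lambda_r$.
The rational isomorphisms $V^*/\R\lambda_k\cong\nu_\chi^\perp\cong V^*/\R\lambda_{k-1}$ pass this property to the earlier lines.
A rational line direction and a rational subspace of codimension $2$ lie in a common rational hyperplane, so none of these lines meets such a subspace.
\end{proof}

\begin{corollary}\label{sharp P}
The function that sends $(B,\lambda,\phi)$ to the coefficient of $x^\lambda\hy^\phi$ in $\vartheta_\lambda$ is in $\#\mathrm P$, where $B$ and $\lambda$ are written in binary and $\phi$ in unary.
\end{corollary}
\begin{proof}
Record each configuration by its occupied slots.
A Hall line of weight $\phi$ is built from $|\phi|$ particles of leaves, and each of its trees has at most $|\phi|$ leaves.
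Let $\|\cdot\|$ denote the sum of the absolute values of the entries, with vectors written in the basis $\alpha_i^\vee$.
The load condition gives
\[\|a\nu_\sigma+b\nu_\tau\|\le2\,|\phi|\,\|B\|\,\|\nu_\sigma\|\,\|\nu_\tau\|.\]
So all vectors, loads and slot positions have polynomially many digits.

Conditions (H1) and (H2) are comparisons of addresses.
By Lemma~\ref{count}, whether a slot is blocked can be tested on polynomially many intervals.
Peelability can be tested greedily.
To test whether a point lies in $\dd(\chi)$ for $\chi=[\sigma,\tau]_{a,b}$, move it parallel to $\bar\nu_\chi$ until it is orthogonal to $\nu_\sigma$, check the direction of the move, and repeat for $\sigma$ and $\tau$.
These tests, and condition (ii), ask for the signs of rational linear forms in $p$ of polynomial size.
Take $p=\sum_i\varepsilon^i\rho_i$, with $\varepsilon>0$ transcendental and sufficiently small.
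Each sign is then the sign of the first nonzero coefficient.
\end{proof}

\section{Roots and walls}\label{root sec}

\subsection{The support}
To locate the walls, we can forget the particles.
Each leaf $i$ is real, with $\eta_i=\delta_i^{-1}$.
If $\sigma$ and $\tau$ are real or imaginary, then Proposition~\ref{trichotomy} says whether $[\sigma,\tau]_{a,b}$ is real, imaginary or empty, and gives its value of $\eta$.
A bracket with an empty tree is empty.
This recursion uses only the quadratic forms \eqref{form} and their reflections.
No cancellation is possible in Theorem~\ref{main}, so we obtain the following result.

\begin{theorem}\label{support}
For any exchange matrix $B$ and general point $p$, we have $f_p(\Scat(B))\ne1$ if and only if $p\in\dd(\chi)$ for some real or imaginary Hall tree $\chi$.
The function $f_p(\Scat(B))$ is a polynomial if and only if there are finitely many such trees and all are real.
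In that case it is a product of binomials $1+\hy^\phi$.
\end{theorem}

A \newword{rescaling} of $B$ is an integer matrix $B'=[c_i^{-1}b_{ij}c_j]$, where the $c_i$ are positive rational numbers.
For example, the Langlands dual $-B^T$ is a rescaling.
Multiplying the $c_i$ by a common factor, we may assume that each $c_i^{-1}$ is an integer.
We can then realize $B'$ in the same space $V$, with the same form $\omega$, using simple roots $c_i\alpha_i$ and simple co-roots $c_i^{-1}\alpha_i^\vee$.

\begin{corollary}
If $B'$ is a rescaling of $B$, then $\Scat(B)$ and $\Scat(B')$ have nontrivial functions at the same general points.
\end{corollary}
\begin{proof}
Match the trees for $B$ and $B'$ recursively so that corresponding vectors span the same ray, and use the same order on both sets of trees.
Corresponding trees have the same cones, and one is a Hall tree exactly when the other is.
The form \eqref{form} is unchanged if $\nu_\sigma$ is multiplied by $c$ and $\eta_\sigma$ by $c^2$, and the leaves are rescaled in just this way.
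By induction, Proposition~\ref{trichotomy} classifies corresponding trees alike.
\end{proof}

\subsection{Every wall is normal to a root}
Our last goal is the following theorem.
Roots may be real or imaginary.

\begin{theorem}\label{root thm}
For every exchange matrix $B$, every wall of $\Scat(B)$ with a nontrivial function is normal to a root of the Cartan matrix $A$.
\end{theorem}

When $B$ is acyclic and skew-symmetric, this is \cite[Theorem~2.3]{R}, which rests on the connection with quiver representations \cite{Br,GHKK}.
We reduce to that case in two steps.
Both use a standard criterion.

\begin{lemma}\label{Kac}
Let $\Sigma\subseteq Q^+\cup(-Q^+)$ be a $W$-invariant set of vectors with connected supports.
Then every vector in $\Sigma$ is parallel to a root.
\end{lemma}
\begin{proof}
We may assume $\Sigma=-\Sigma$.
Given a $W$-orbit that meets $Q^+$, choose $\phi$ in the intersection with $|\phi|$ minimal.
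If $\phi$ is not parallel to a simple root, then each $s_i\phi$ lies in $Q^+$, so $|s_i\phi|\ge|\phi|$.
Then $\phi$ is an imaginary root by \cite[Theorem~5.4]{Kac}.
\end{proof}

The first step is folding.

\begin{proposition}\label{acyclic}
Theorem~\ref{root thm} holds when $B$ is acyclic.
\end{proposition}
\begin{proof}
Index $B$ so that $b_{ij}\ge0$ for $i<j$.
Let $T$ be the product of the crossings along a path from the positive orthant to the negative orthant.
Mutating at $n,n-1,\dots,1$ gives a path through orthants that are cones of the $\mathbf g$-vector fan.
So $T=\Psi_1\cdots\Psi_n$, by \cite[Theorems~2.5 and~2.8]{R}.

Consider automorphisms that fix the $y_i$ and multiply each $x_i$ by a series in $\hy$ with constant term $1$.
Given $p\in V^*$, there is at most one factorization $T=T_+T_0T_-$ into such automorphisms in which the nonconstant monomials $\hy^\phi$ of the three factors have $\br{p,\phi}>0$, $\br{p,\phi}=0$ and $\br{p,\phi}<0$ respectively.
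This follows by induction on the degree.
A small generic perturbation of the line $p+\R(\rho_1+\dots+\rho_n)$ gives such a factorization, modulo any fixed degree.
In it, $T_0$ is a product of crossings of the walls that contain $p$.

Put $n_i=\delta_i^{-1}$, and define $\tilde B$ on the disjoint union of the sets $\Z/n_i\Z$ as follows.
For $u\in\Z/n_i\Z$ and $v\in\Z/n_j\Z$, let $g=\gcd(n_i,n_j)$.
Put $\tilde b_{uv}=b_{ij}g/n_i$ if $u\equiv v\pmod g$, and $\tilde b_{uv}=0$ otherwise.
Since $n_jb_{ij}=-n_ib_{ji}$, this is an acyclic skew-symmetric integer matrix.
It is invariant under the shift $u\mapsto u+1$, and $\sum_{u\in\Z/n_i\Z}\tilde b_{uv}=b_{ij}$.
Let $\pi$ be the linear map that sends $\alpha_u$ to $\alpha_i$ for $u\in\Z/n_i\Z$.

Let $p\in\beta^\perp$ be a general point with $f_p(\Scat(B))\ne1$, so that $T_0\ne1$.
The product $\tilde T$ for $\tilde B$ and the point $\tilde p=p\circ\pi$ are invariant under the shift.
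By uniqueness, so are the three factors of $\tilde T$ at $\tilde p$.
They therefore descend along the substitution $x_u\mapsto x_i$, $y_u\mapsto y_i$, which sends $\hy^\phi$ to $\hy^{\pi\phi}$.
Since $\tilde T$ descends to $T$, the factor $\tilde T_0$ descends to $T_0$.
Hence $\tilde p$ lies on a nontrivial wall of $\Scat(\tilde B)$.
That wall is normal to a root $\tilde\beta$, and $\br{p,\pi\tilde\beta}=0$, so $\pi\tilde\beta$ is parallel to $\beta$.

Finally, $\pi$ intertwines $\prod_{u\in\Z/n_i\Z}s_u$ with $s_i$.
So Lemma~\ref{Kac} applies to the image under $\pi$ of the root system of $\tilde B$.
\end{proof}

The second step uses the combinatorial model, through the following comparison.

\begin{proposition}\label{compare}
Let $\E$ be a consistent scattering diagram for the form $\omega$ that contains the initial walls, and whose wall functions have nonnegative integer coefficients.
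Then $f_p(\E)\ge f_p(\Scat(B))$, coefficient by coefficient, at every general point $p$.
\end{proposition}
\begin{proof}
Argue by induction on the degree, and along the half-lines in the proof of Theorem~\ref{main}, starting from large $s$.
For large $s$, the function of $\Scat(B)$ is $1$ or $1+\hy^{\alpha_i}$, and the inequality holds.

At a face of codimension $2$, both diagrams satisfy \eqref{local}.
Regard each $f_\psi^+$ as the series of a wall datum with vector $\psi^\vee$.
By Proposition~\ref{collect} and (F1), the coefficient of $\hy^\phi$ in the corresponding $f^-$ counts objects built from the particles of these data.
Only particles of weight $\phi$ or of smaller degree are used, and enlarging the sets of particles enlarges the set of objects.
So the inequality passes from $q+\varepsilon\bar\phi$ to $q-\varepsilon\bar\phi$.
\end{proof}

We now find a suitable $\E$ inside an acyclic diagram.
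The construction imitates the familiar passage from a quiver to its bipartite double.

\begin{proof}[Proof of Theorem~\ref{root thm}]
Let $B^\sharp$ be the matrix
\[B^\sharp=\begin{bmatrix}0&I_n+[B]_+\\-I_n-[-B]_+&0\end{bmatrix},\]
indexed by $1^+,\dots,n^+,1^-,\dots,n^-$, where $[\,\cdot\,]_+$ replaces negative entries by zero.
It is acyclic, and it is skew-symmetrizable with $\delta_{i^\pm}=\delta_i$.
Define $\iota(\alpha_i)=\alpha_{i^+}+\alpha_{i^-}$.
Adding the four blocks shows that $\iota$ preserves $\omega$.
The same computation for the Cartan matrices shows that $\iota$ intertwines $s_i$ with the reflection in the real root $\iota(\alpha_i)$.

Choose $q$ with $\br{q,\alpha_{i^-}}=-\br{q,\alpha_{i^+}}=\varepsilon_i$, where the $\varepsilon_i$ are positive and linearly independent over $\mathbb Q$.
The rational vectors orthogonal to $q$ are exactly those in $\iota(V)$.
So the tangent cones at $q$ of the walls of $\Hall(B^\sharp)$ are pulled back from cones in $V^*$.
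With $\hy^{\iota\phi}$ replaced by $\hy^\phi$ in their functions, these cones form a scattering diagram $\E$ for $\omega$.
Small loops near $q$ show that $\E$ is consistent, and its functions have nonnegative integer coefficients.

The Hall tree $[i^+,i^-]_{1,1}$ has one particle, of weight $\iota(\alpha_i)$.
Its cone is the half of $\iota(\alpha_i)^\perp$ where $\alpha_{i^+}\le0$, and $q$ lies in the relative interior of this cone.
So $\E$ contains the initial walls for $B$.

By Proposition~\ref{compare}, if $\Scat(B)$ has a nontrivial wall normal to $\beta$, then $\Scat(B^\sharp)$ has a nontrivial wall normal to $\iota(\beta)$.
By Proposition~\ref{acyclic}, $\beta$ belongs to the set $\Sigma$ of nonzero $\phi\in Q$ such that $\iota(\phi)$ is parallel to a root for $B^\sharp$.
This set is $W$-invariant and lies in $Q^+\cup(-Q^+)$.
The support of $\phi$ is connected whenever the support of $\iota(\phi)$ is.
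Lemma~\ref{Kac} completes the proof.
\end{proof}

\end{document}
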